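\documentclass[11pt]{article}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{geometry,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\Sphere}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\intd}{\,\mathrm{d}}
\newcommand{\db}{\bar\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title{Crystallization of confined magnetic skyrmions at large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
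\maketitle

\begin{abstract}
  We determine the states of least energy and large topological degree $d$ in an ultrathin ferromagnetic film with Dzyaloshinskii-Moriya interaction (DMI), on a bounded $C^2$ domain with Dirichlet boundary data. For every fixed nonzero DMI strength and all nonnegative values of the anisotropy and the applied field, such a state consists of $d+o(d)$ N\'eel skyrmions of degree one with a common, explicit radius. The skyrmions fill the domain uniformly, and near all but a vanishing fraction of them they form a triangular lattice. We compute the least energy up to an error $o(1/d)$. The results also hold for parameters that vary with $d$, which covers large samples and the crossover from Coulomb to Yukawa interaction. No symmetry, periodicity or separation of the skyrmions is assumed. The proof reduces the micromagnetic energy, uniformly in the degree, to that of point charges in a neutralizing background. The recent theorem on universal optimality of the triangular lattice then identifies the arrangement.
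\end{abstract}

\tableofcontents

\section{Introduction}

In a ferromagnet without inversion symmetry, the Dzyaloshinskii-Moriya interaction (DMI) stabilizes localized textures of topological degree one, called magnetic skyrmions. They were predicted to form hexagonal arrays \cite{BH}, and it is in this form that they were first observed \cite{Muh,Yu}. In the continuum theory the magnetization is a map from a planar domain into $\Sphere^2$, and the number of skyrmions enters only through its degree. It is therefore a basic problem to show that a state of large degree and least energy is made of individual skyrmions, and to find their arrangement.

A single skyrmion is well understood. In the plane, minimizers of degree one exist \cite{Mel}, and for weak DMI they are close to Belavin-Polyakov profiles, the harmonic maps of degree one \cite{BMS}. Their uniqueness and radial symmetry were proved recently \cite{DMSS,Duan,Li}. Monteil, Muratov, Simon and Slastikov \cite{MMSS} introduced the problem on a bounded domain with Dirichlet data. They derived a renormalized energy that selects the radius and the position of one skyrmion as the DMI vanishes. They also asked whether several skyrmions can be described in a similar way, as is the case for Ginzburg-Landau vortices. The obstacle is that the rigidity estimate of \cite{BMS} fails in degree two \cite{DSW}, and its replacement in higher degree \cite{Rup} has constants that depend on the degree.

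Muratov, Simon and Slastikov \cite{MSS} subsequently constructed minimizers of higher degree on large or slender domains, and proved that their energy concentrates at points for large anisotropy. Their work leaves open whether a state of higher degree splits into skyrmions of degree one. It also leaves open whether many skyrmions fill the sample or gather near its edge. For skyrmion lattices, the results known to us concern special potentials with a Bogomolny structure \cite{BRS,HST,IMRS}, periodic solutions of a Ginzburg-Landau variant of the model \cite{LM}, or trial states and numerics \cite{RSN,SSW}.

In this paper we answer the questions of splitting, distribution and arrangement at high skyrmion density. Let $\kappa>0$ be the DMI strength, $Q\ge1$ the quality factor and $h\ge0$ the applied field, all fixed and otherwise arbitrary. We prove that the least energy in degree $d$ on a domain $\Omega$ is
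\begin{align}\label{eq:intro}
  E_d=8\pi d-\kappa^2|\Omega|+\frac{\kappa^2|\Omega|^2}{8\pi d}
  \left[\big(\kappa^2+2(Q-1+h)\big)\log\frac{c_\triangle d}{\kappa^2|\Omega|}-\frac{\kappa^2}2-2(Q-1)\right]+o\Big(\frac1d\Big)
\end{align}
as $d\to\infty$, where $c_\triangle=128\pi^4/(3\Gamma(1/3)^6)\approx11.24$. Every configuration that attains this energy up to $o(1/d)$ is a uniformly distributed, locally triangular array of $d+o(d)$ N\'eel skyrmions of radius $\kappa|\Omega|/(4\pi d)$. This is a counterpart for skyrmions of the theorem of Sandier and Serfaty \cite{SS}, which derives a Coulomb renormalized energy for Abrikosov vortices from the Ginzburg-Landau model.

\subsection{Informal discussion of the results}

We choose the unit of length so that the degree per unit area is one, and let $\eps\ll1$ be the skyrmion radius in these units. Let $w$ be the stereographic coordinate of the magnetization, normalized so that a N\'eel skyrmion centered at $a$ is $w=z-a$, and let $v=1/w$. The exchange and DMI energies combine into a square that penalizes $\db v+\pi$ away from the poles of $v$. This completion of the square is known from \cite{BRS,HST}. Hill, Slastikov and Tchernyshyov \cite{HST} also wrote down the periodic solutions of $\db v=-\pi$, on which our competitors are modeled. If $v$ has simple poles of residue one, then $\bar v$ is the electric field of unit charges in a uniform background. The rest of the energy is essentially $\int|v|^2$, cut off at the cores.

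The main difficulty is to justify this picture for an arbitrary map of low energy. The residues of $v$ are not quantized, poles may cluster on any scale, and the arrangement affects the energy only below a divergent self-energy. Our substitute for the rigidity of harmonic maps is an exact identity that expresses the self-energy through null Lagrangians and a weighted integral of $|\nabla(w-z)|^2$. Weighted Jacobians and divergences of this kind were used to calibrate a single skyrmion in \cite{DMSS,Duan}. Here we calibrate only the part of the energy that comes from a small disk $\{|w|<2\eta\}$ in the target. For a well-chosen $\eta$, a maximal function argument then locates the skyrmions and counts them accurately. We decompose the remaining energy by the heat kernel, in the spirit of \cite{PS}. Short times complete the self-energy, and the other times give Gaussian pair energies of the skyrmion centers.

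At this point we apply the universal optimality of the triangular lattice, conjectured by Cohn and Kumar \cite{CK} and proved in the preprints \cite{OAI}. Equality for all Gaussians fixes the distribution of distances between the centers, and a count of nearest neighbors yields the lattice. Uniqueness statements for exact minimizers of pair energies have been obtained in \cite{FP,MS}. We need a version for almost minimizers and include its short proof.

\subsection{Outline of the paper}

Section \ref{sec:main} contains the setting and the results. In section \ref{sec:stereo} we rewrite the energy, and in section \ref{sec:upper} we construct competitors. Section \ref{sec:lower} proves the lower bound. Section \ref{sec:limit} treats the resulting problem for point configurations, and section \ref{sec:proofs} concludes.

\section{Main results}\label{sec:main}

\subsection{Definition of the energy}

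Let $\Omega\subset\R^2\cong\Cx$ be a bounded domain of class $C^2$. For $\kappa>0$, $Q\ge1$, $h\ge0$ and $m=(m',m_3)\in H^1(\Omega;\Sphere^2)$ we set
\begin{align}
  \E(m)=\int_\Omega\Big(|\nabla m|^2-2\kappa\, m'\cdot\nabla m_3+(Q-1)|m'|^2+2h(1+m_3)\Big)\intd x .
\end{align}
For $h=0$ this is the energy of \cite{MMSS,MSS}. The degree, the admissible classes and the least energies are
\begin{gather}
  \mathcal N(m)=\frac1{4\pi}\int_\Omega m\cdot(\partial_1m\times\partial_2m)\intd x,\\
  \A_d=\{m\in H^1(\Omega;\Sphere^2): m=-e_3\text{ on }\partial\Omega,\ \mathcal N(m)=d\},\qquad E_d=\inf_{\A_d}\E .
\end{gather}
Admissible maps are extended by $-e_3$ outside $\Omega$. The Belavin-Polyakov profile of N\'eel type is
\begin{align}
  \Phi(z)=\Big(-\frac{2z}{1+|z|^2},\ \frac{1-|z|^2}{1+|z|^2}\Big),\qquad\Phi(\infty)=-e_3 .
\end{align}
It has degree one and Dirichlet energy $8\pi$.

\subsection{Statement of the results}

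We let $d\to\infty$ along any sequence of integers. The parameters $\kappa,Q,h$ may depend on $d$, subject to
\begin{align}\label{eq:H}
  \frac{\kappa^2}{d}\to0,\qquad d^{-1/4}\le\kappa^2+Q-1+h\le C_0d,\qquad\kappa\ge\exp(-d^{1/4})
\end{align}
for some $C_0>0$ and all large $d$. Fixed parameters satisfy \eqref{eq:H}. By scaling, \eqref{eq:H} also covers a fixed material on the dilated domains $\lambda\Omega$, $\lambda\ge1$, whenever the density $d/\lambda^2$ diverges, however slowly. It further covers a fixed positive density and a fixed anisotropy with vanishing DMI strength.

The mean spacing of the skyrmions is $\ell=(|\Omega|/d)^{1/2}$. Their radius will be $\rho=\eps\ell$, where $\eps\in(0,e^{-1})$ and $\mu>0$ are defined by
\begin{align}\label{eq:eps}
  \kappa\ell=4\pi\eps+2\mu^2\eps L,\qquad\mu^2=8\pi^2\eps^2+\ell^2(Q-1+h),\qquad L=\log\frac1\eps .
\end{align}
By monotonicity in $\eps$, there is exactly one solution for large $d$. The number $\mu$ is an inverse screening length. We also put
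\begin{align}
  \theta=\frac{4\pi^2\eps^2+\ell^2h}{\mu^2}\in(0,1].
\end{align}

Let $\triangle\subset\R^2$ be the triangular lattice of covolume one, and let
\begin{align}
  G_t(z)=\frac{e^{-|z|^2/4t}}{4\pi t},\qquad\Theta(t)=\sum_{a\in\triangle}G_t(a),\qquad c_*=\log2-\frac\gamma2,
\end{align}
where $\gamma$ is Euler's constant. The renormalized energy of $\triangle$ is the continuous function of $\mu\ge0$ given by
\begin{align}\label{eq:W}
  W(\mu)=c_*+2\pi\int_0^\infty\Big(e^{-\mu^2t}(\Theta(t)-1)-\frac{\one_{\{t<1\}}}{4\pi t}\Big)\intd t .
\end{align}
It is a Yukawa energy for $\mu>0$ and a Coulomb energy for $\mu=0$.

\begin{definition}
  Let $R>0$ and $\tau\in(0,\frac12)$. A set $X\subset\R^2$ is $(R,\tau)$-triangular at $x\in X$ if there is $O\in SO(2)$ with the following two properties. Every point of $X\cap B_R(x)$ is within distance $\tau$ of $x+O\triangle$. Every point of $(x+O\triangle)\cap B_R(x)$ is within distance $\tau$ of exactly one point of $X$.
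\end{definition}

\begin{theorem}\label{thm:main}
  Assume \eqref{eq:H}. Then, as $d\to\infty$,
  \begin{align}\label{eq:main}
    \frac{E_d}d=8\pi-16\pi^2\eps^2-8\pi\mu^2\eps^2\Big(L+\frac{1-\theta}2-W(\mu)+o(1)\Big).
  \end{align}
  Let $m_d\in\A_d$ satisfy $\E(m_d)\le E_d+o(\mu^2\eps^2d)$. Then there are sets $X_d\subset\Omega$ of $d+o(d)$ points, and numbers $n_d\to\infty$ with $n_d\rho/\ell\to0$, such that the following holds.
  \begin{enumerate}[(i)]
  \item \emph{Splitting.} The disks $B_a=B_{n_d\rho}(a)$, $a\in X_d$, are disjoint, and
    \begin{align}\label{eq:split}
      \sum_{a\in X_d}\int_{B_a}\Big|\nabla\Big(m_d-\Phi\Big(\frac{\cdot-a}\rho\Big)\Big)\Big|^2\intd x+\int_{\Omega\setminus\bigcup_aB_a}|\nabla m_d|^2\intd x=o(d).
    \end{align}
  \item \emph{Uniform filling.} The measures $d^{-1}\sum_{a\in X_d}\delta_a$ converge weakly to $|\Omega|^{-1}\one_\Omega\intd x$.
  \item \emph{Crystallization.} For every $R>0$ and $\tau\in(0,\frac12)$, the set $\ell^{-1}X_d$ is $(R,\tau)$-triangular at all but $o(d)$ of its points.
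  \end{enumerate}
\end{theorem}

The theorem applies to minimizers whenever they exist, but it does not require the infimum to be attained. Its proof uses the following special case of universal optimality, for Gaussians and periodic configurations.

\begin{theorem}[\cite{OAI}]\label{thm:U}
  Let $X\subset\R^2$ be a union of $N$ distinct cosets of a lattice, with representatives $x_1,\dots,x_N$ and with one point per unit area. Then for every $t>0$,
  \begin{align}
    \frac1N\sum_{i=1}^N\sum_{y\in X}G_t(x_i-y)\ge\Theta(t).
  \end{align}
\end{theorem}

\subsection{Fixed material parameters}

\begin{corollary}\label{cor:fixed}
  Fix $\kappa>0$, $Q\ge1$ and $h\ge0$. Then \eqref{eq:intro} holds, and $\rho=(1+o(1))\kappa|\Omega|/(4\pi d)$. Conclusions (i)--(iii) of Theorem \ref{thm:main} hold for all $m_d\in\A_d$ with $\E(m_d)\le E_d+o(1/d)$.
\end{corollary}

The lattice also arises without a constraint on the degree if the energy contains a scalar chirality term $-\lambda\mathcal N(m)$. This term acts as a chemical potential for skyrmions.

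\begin{corollary}\label{cor:chem}
  Fix $\kappa>0$, $Q\ge1$ and $h\ge0$. For $0<\lambda<8\pi$ the functional $\E-\lambda\mathcal N$ has a minimizer $m_\lambda$ over $\bigcup_{d\in\mathbb Z}\A_d$. As $\lambda\uparrow8\pi$, any such minimizers satisfy
  \begin{align}
    \mathcal N(m_\lambda)^2=(1+o(1))\,\frac{\kappa^2|\Omega|^2\big(\kappa^2+2(Q-1+h)\big)}{16\pi}\,\frac{|\log(8\pi-\lambda)|}{8\pi-\lambda},
  \end{align}
  as well as conclusions (i)--(iii) of Theorem \ref{thm:main} with $d=\mathcal N(m_\lambda)$.
\end{corollary}

\subsection{A note on the scope of the results}

Theorem \ref{thm:U} is used once, in Step 2 of the proof of Proposition \ref{prop:points}. Without it, our arguments still give \eqref{eq:intro} with error $O(1/d)$, together with the splitting into uniformly distributed bubbles of degree one; see Remark \ref{rem:without}.

The condition $\kappa^2\ll d$ says that the skyrmions are small compared with their spacing. We do not treat lattices in which these two lengths are comparable, nor the dilute regime $Q-1+h\gg d$. The two lower bounds in \eqref{eq:H} serve only to construct competitors near $\partial\Omega$. Finally, the rotation in (iii) may depend on the point, so grain boundaries are not excluded.

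\subsection*{Notation and presentation}

We always assume \eqref{eq:H} and take $d$ large. Constants $c,C>0$ are independent of $d$, and further dependencies are shown by subscripts. The symbol $o(\cdot)$ refers to $d\to\infty$ with all auxiliary parameters fixed. We write $\partial=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$. The norm of $L^p(\R^2)$ is $\|\cdot\|_p$, and $\|\cdot\|_*$ is the norm on measures that is dual to $W^{1,\infty}(\R^2)$. We will use the expansion of the exponential integral in the form
\begin{align}\label{eq:E1}
  2\pi\int_0^{t_0}G_t(z)\intd t=-\log|z|+c_*+\tfrac12\log t_0+O(|z|^2/t_0).
\end{align}
In each part below, the statements come first and their proofs follow.

\section{The energy in stereographic coordinates}\label{sec:stereo}

From now on we work on $D=\ell^{-1}\Omega$, which has area $d$, and write $m$ for $m(\ell\,\cdot)$. We define $w,v:\Cx\to\Cx\cup\{\infty\}$ by
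\begin{align}
  m=\Phi(w/\eps),\qquad v=1/w ,
\end{align}
so that $v=0$ outside $D$. Derivatives of $v$ and $w$ are taken pointwise where the function is finite, and are set to zero elsewhere. In particular, $\db v$ contains no Dirac masses. We put
\begin{align}
  \Lambda=\frac4{\mu^2},\qquad f=\db v+\pi,\qquad\xi^2=|\nabla(w-z)|^2=2|\partial w-1|^2+2|\db w|^2,
\end{align}
and introduce two functions of $r\in[0,\infty]$,
\begin{align}
  s=\frac{r^2}{r^2+\eps^2},\qquad p=\frac{r^2+\theta\eps^2}{(r^2+\eps^2)^2}=\frac{(1-s)(s+\theta(1-s))}{\eps^2}.
\end{align}
\emph{In integrals involving the magnetization, functions of $r$ are evaluated at $r=|w|$, and the domain is $D$ unless indicated.} Thus $s=(1-m_3)/2$. The reduced energy and the rescaled Dirichlet excess are
\begin{align}\label{eq:J}
  J=\int\Big(\Lambda s^2|f|^2+4Ls^2\Re\db v+p\Big)+\big(2\pi L+\pi(1-\theta)\big)d,\qquad Z=\int s^2|\db v|^2 .
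\end{align}

\begin{lemma}\label{lem:rewrite}
  We have $\eps\to0$, $L\le Cd^{1/4}$ and $c\le\Lambda\le Cd^{5/4}$. Every $m\in\A_d$ satisfies
  \begin{gather}
    \int|\nabla m|^2=8\pi d+16\eps^2Z,\label{eq:excess}\\
    \E(m)=\Big(8\pi-16\pi^2\eps^2-4\pi\mu^2\eps^2(2L+1-\theta)\Big)d+4\mu^2\eps^2J.\label{eq:EJ}
  \end{gather}
\end{lemma}

Hence \eqref{eq:main} is equivalent to $\inf_{\A_d}J=2\pi W(\mu)d+o(d)$.

We call $m\in\A_d$ \emph{smooth} if $m+e_3\in C_c^\infty(D;\R^3)$. Such maps are dense in $\A_d$: one first moves the support of $m+e_3$ into $D$, and then mollifies and projects as in \cite{SU}. For a weight $q=q(r)$ we write
\begin{align}
  M_q(r)=2\pi\int_0^rq(t)\,t\intd t,\qquad\wt M_q(r)=M_q(r)-\pi r^2q(r).
\end{align}
The last identity in the next lemma is the basis of all our lower bounds.

\begin{lemma}\label{lem:null}
  Let $m\in\A_d$ be smooth. If $q\ge0$ is a bounded Borel function with bounded support, then
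  \begin{align}\label{eq:area}
    \int q\le2dM_q(\infty)+\int q\,\xi^2 .
  \end{align}
  If $q(|\cdot|)\in C_c^\infty(\Cx;\R)$, then $M_q(|w|)v$ extends to a function in $C_c^\infty(D)$, and almost everywhere
  \begin{align}\label{eq:flux}
    \db\big(M_q(|w|)v\big)=\wt M_q(|w|)\,\db v+\pi q(|w|)\,\overline{\partial w}.
  \end{align}
  For such $q$, and also for $q=p\one_{[0,\eta)}$ with $\eta>0$, we have
  \begin{align}\label{eq:master}
    \begin{split}
      J={}&\int\Big(\Lambda s^2|f|^2+p-q+\tfrac12q\,\xi^2-2q|w|^4|\db v|^2\Big)\\
      &+\int\Big(4Ls^2-\frac2\pi\wt M_q\Big)\Re\db v+\big(2\pi L+\pi(1-\theta)-M_q(\infty)\big)d .
    \end{split}
  \end{align}
\end{lemma}

We also need some elementary properties of $p$. Let $e(r)=Ls(1-s)+\one_{\{r\ge\eps\}}\log(1/r)$.

\begin{lemma}\label{lem:p}
  We have $s^2/r^2\le p\le(r^2+\eps^2)^{-1}$, $p(0)\ge\pi^2\Lambda$, and
  \begin{align}\label{eq:Mp}
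    M_p(r)=\pi\log(1+r^2/\eps^2)-\pi(1-\theta)s .
  \end{align}
  If $\eps\le\eta\le\frac14$, then $M_{e^2}(\eta)\le C$, and on $[0,\eta]$ we have
  \begin{gather}
    p\ge\min\{p(0),p(\eta)\},\qquad r^4p\le2\eta^2s^2,\\
    \Big|4Ls^2-\frac2\pi\wt M_p\Big|\le Cse,\qquad e^2\le C(\eps^2L^2+\eta^2\log^2\eta)\,p .\label{eq:e}
  \end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:rewrite}]
  By \eqref{eq:H} and \eqref{eq:eps} we have $4\pi\eps\le\kappa\ell\to0$ and $\mu\le C$. Hence $\kappa\ell\le C\eps^{1/2}$, which gives $L\le Cd^{1/4}$. If $\mu^2L\ge1$, then $\Lambda\le4L$. Otherwise $\kappa\ell\le C\eps$, and so $\mu^2\ge c\ell^2(\kappa^2+Q-1+h)\ge cd^{-5/4}$.

  By conformality of $\Phi$,
  \begin{align*}
    |\nabla m|^2=8\eps^2s^2(|\partial v|^2+|\db v|^2),\qquad m\cdot(\partial_1m\times\partial_2m)=4\eps^2s^2(|\partial v|^2-|\db v|^2),
  \end{align*}
  which proves \eqref{eq:excess}. Viewing $\bar v$ as a vector field, we have $m'=-2\eps s\bar v$, $m_3=1-2s$ and $\operatorname{div}\bar v=2\Re\db v$. Since $s^2\bar v=-sm'/(2\eps)\in H^1_0(D)$,
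  \begin{align*}
    -2\int m'\cdot\nabla m_3=-4\eps\int\bar v\cdot\nabla(s^2)=8\eps\int s^2\Re\db v .
  \end{align*}
  Therefore
  \begin{align}\label{eq:bog}
    \E(m)-8\pi\mathcal N(m)=\int\Big(s^2\big(16\eps^2|\db v|^2+8\kappa\ell\eps\Re\db v\big)+4\ell^2(1-s)\big((Q-1)s+h\big)\Big).
  \end{align}
  We insert $8\kappa\ell\eps=32\pi\eps^2+16\mu^2\eps^2L$ and complete the square $|\db v+\pi|^2$. Then \eqref{eq:EJ} follows from
  \[
    16\pi^2\eps^2(1-s^2)+4\ell^2(1-s)\big((Q-1)s+h\big)=4\mu^2\eps^2p .\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:null}]
  The map $w$ has degree $d$ and $\det\nabla w=|\partial w|^2-|\db w|^2$. By the area formula,
  \begin{align}\label{eq:deg}
    \int q\det\nabla w=dM_q(\infty).
  \end{align}
  Together with $1\le2|\partial w|^2+2|\partial w-1|^2=2\det\nabla w+\xi^2$, this gives \eqref{eq:area}.

  For smooth $q$, the function $\zeta\mapsto M_q(|\zeta|)/\zeta$ is smooth on the Riemann sphere and vanishes at infinity. Formula \eqref{eq:flux} follows from $\db M_q(|w|)=\pi q(|w|)(w\overline{\partial w}+\bar w\db w)$ and $\db w=-w^2\db v$. Integrating it yields $\pi\int q\Re\partial w=-\int\wt M_q\Re\db v$. We now multiply the pointwise identity
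  \begin{align*}
    1=\tfrac12\xi^2-2|\db w|^2-\det\nabla w+2\Re\partial w
  \end{align*}
  by $q(|w|)$, integrate, and use \eqref{eq:deg}. The result is
  \begin{align*}
    \int q=\int q\Big(\tfrac12\xi^2-2|w|^4|\db v|^2\Big)-dM_q(\infty)-\frac2\pi\int\wt M_q\Re\db v ,
  \end{align*}
  which is \eqref{eq:master}. For $q=p\one_{[0,\eta)}$ we take smooth weights that increase to $q$ and equal $p$ on $[0,\eta/2]$, and apply dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:p}]
  The first bounds, the bound on $r^4p$ and \eqref{eq:Mp} follow by direct computation. The derivative of $p$ has the sign of $(1-2\theta)\eps^2-r^2$, so the minimum of $p$ over an interval is attained at an endpoint. Next,
  \begin{align*}
    \wt M_p=\pi\big(-\log(1-s)-s-(1-\theta)s^2\big).
  \end{align*}
  For $r<\eps$ we have $s<\frac12$ and $\wt M_p=O(s^2)$. For $\eps\le r\le\frac14$ we have $s\ge\frac12$ and $\wt M_p=2\pi L+O(\log(1/r))$. This proves the first bound in \eqref{eq:e}. The second holds because $s(1-s)\le\eps^2p$, and because $4r^2p\ge1$ for $r\ge\eps$. Finally, $M_{(1-s)^2}(\infty)=\pi\eps^2$ gives $M_{e^2}(\eta)\le C$.
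\end{proof}

\section{Construction of a confined lattice}\label{sec:upper}

The coefficient $\Lambda$ can be of order $d$ or larger, so a lattice cannot simply be cut off near the boundary. We instead modulate its residues slowly across a boundary layer and remove the resulting error by a finite series of correctors.

\begin{proposition}\label{prop:upper}
  We have $\inf_{\A_d}J\le2\pi W(\mu)d+o(d)$.
\end{proposition}

\begin{proof}
  \textit{Step 1: The periodic field.}
  Let $V$ be the hexagonal cell of $\triangle$ around the origin, and let
  \begin{align*}
    H(z)=2\pi\int_0^\infty e^{-\mu^2t}\Big(\sum_{a\in\triangle}G_t(z-a)-1\Big)\intd t .
  \end{align*}
  This is the periodic solution with mean zero of $(-\Delta+\mu^2)H=2\pi(\sum_a\delta_a-1)$. Since $\mu\le C$, elliptic estimates bound $H+\log|z|$ uniformly in $W^{2,4}(V)\subset C^1(\overline V)$. By \eqref{eq:W} and \eqref{eq:E1}, its value at the origin is $W(\mu)$. Green's formula therefore gives, for small $r>0$,
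  \begin{align}\label{eq:green}
    \int_{V\setminus B_r}|\nabla H|^2+\mu^2\int_VH^2=2\pi\log\frac1r+2\pi W(\mu)+O(r|\log r|).
  \end{align}
  Put $v_1=-2\partial H$. Then $|v_1|=|\nabla H|$, $|v_1-1/z|\le C$ in $V$, and $\db v_1=-\pi-\frac12\mu^2H$ outside $\triangle$. For $1\le i\le8$ let $v_{i+1}$ be the periodic solution with mean zero of $\db v_{i+1}=v_i$ in distributions. The functions $v_2-\bar z/z$ and $v_3,\dots,v_9$ are uniformly bounded in $W^{1,4}(V)$. In particular, $|v_i|\le C$ for $i\ge2$.

  \textit{Step 2: The boundary layer.}
  Let $R=d^{1/20}$ and $b=\operatorname{dist}(\cdot,\R^2\setminus D)$. On $\{0<b<c\sqrt d\}$ the function $b$ is of class $C^2$, with $|\nabla^2b|\le Cd^{-1/2}$. Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $(-\infty,2]$, $\zeta<1$ on $(2,\infty)$ and $\zeta=0$ on $[3,\infty)$. Put $\omega(t)=1-(t\zeta(t))'$, which is positive exactly for $t>2$. Let $b_R$ be the convolution of $b$ with a radial mollifier at scale $R/2$, and define
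  \begin{align*}
    v_0=-4\pi\,b\,\zeta(b/R)\,\partial b,\qquad g=\omega(b_R/R).
  \end{align*}
  Then $g=0$ on $\{b\le\frac32R\}$, $g=1$ on $\{b\ge\frac72R\}$, and $|\nabla^ig|\le C_iR^{-i}$. Between these two sets we have $|b_R-b|\le CR^2d^{-1/2}$. Since $|\partial b|^2=\frac14$, it follows that
  \begin{align*}
    |\db v_0+\pi-\pi g|\le CRd^{-1/2}\one_{\{b<4R\}}\quad\text{in }D .
  \end{align*}
  We set
  \begin{align}
    v=v_0+\sum_{i=0}^8(-1)^i(\db^ig)\,v_{i+1}.
  \end{align}
  The derivative of the sum telescopes to $g\db v_1+(\db^9g)v_9$. As $R^{-9}=Rd^{-1/2}$, we obtain
  \begin{align}\label{eq:fup}
    |f+\tfrac12\mu^2gH|\le CRd^{-1/2}\one_{\{b<4R\}}\quad\text{in }D .
  \end{align}

  \textit{Step 3: The degree.}
  If $a\in\triangle$ and $g(a)>0$, then $(z-a)v$ is of class $W^{1,4}$ near $a$ and equals $g(a)$ at $a$. So $w=1/v$ has a zero of index one there. If $g(a)=0$, then $g$ vanishes to infinite order at $a$, and $v$ itself is of class $W^{1,4}$ near $a$. Hence $m=\Phi(w/\eps)\in\A_N$, where $N=\#\{a\in\triangle:g(a)>0\}$. The cells of these $N$ points lie in $D$, so $N\le d$.

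  To reach degree $d$, we add to $v$ a total of $d-N$ terms $\tau\varphi_i/(z-z_i)$. Here the $z_i\in D\setminus\triangle$ are distinct, and $\varphi_i\in C_c^\infty(D\setminus\triangle)$ equals one near $z_i$. As $\tau\to0$, the pointwise derivative $\db v$ changes by $O(\tau)$ uniformly, while $s$ and $p$ converge boundedly almost everywhere. It therefore suffices to estimate the expression \eqref{eq:J} for $v$ itself.

  \textit{Step 4: The energy.}
  There are at most $d$ cells contained in $\{b\ge4R\}$, and $v=v_1$ on them. The rest of $D$ is covered by $CR\sqrt d$ cells. Since $\Lambda R^3d^{-1/2}\le Cd^{9/10}$, estimate \eqref{eq:fup} gives
  \begin{align}\label{eq:up1}
    \Lambda\int s^2|f|^2\le d\,\mu^2\int_VH^2+o(d).
  \end{align}
  We have $p\le\min\{|v|^2,\eps^{-2}\}$ and $|v|\le C(R+\operatorname{dist}(\cdot,\triangle)^{-1})$. Hence the boundary cells contribute at most $CR\sqrt d(R^2+L)=o(d)$ to $\int p$. Near the origin we have $1/|v_1|=|z|(1+O(|z|))$, and $|rp'|\le4p$. So for small fixed $r$ each interior cell contributes at most
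  \begin{align*}
    M_p(r)+Cr+\int_{V\setminus B_r}|\nabla H|^2 .
  \end{align*}
  We combine this with \eqref{eq:Mp}, \eqref{eq:green} and \eqref{eq:up1}, and let $r\to0$ after $d\to\infty$. This yields
  \begin{align}\label{eq:up2}
    \int\big(\Lambda s^2|f|^2+p\big)\le\big(2\pi L-\pi(1-\theta)+2\pi W(\mu)+o(1)\big)d .
  \end{align}
  Since $H$ has mean zero, \eqref{eq:fup} gives $\int\db v=-\pi d+O(R\sqrt d)$. We also have $\int|\db v|^2\le Cd$ and $\int(1-s)^2\le\int\min\{\eps^2|v|^2,1\}\le C\eps^2Ld$. Therefore
  \begin{align*}
    4L\int s^2\Re\db v=-4\pi Ld+O(LR\sqrt d+\eps L^{3/2}d)=-4\pi Ld+o(d).
  \end{align*}
  Adding this to \eqref{eq:up2} proves the claim.
\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{Preliminaries}

A first application of \eqref{eq:master} bounds the deviation of $\nabla w$ from the identity by a constant per skyrmion. This is much less than $\int p$, which is of order $L$ per skyrmion.

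\begin{lemma}\label{lem:apriori}
  There is $\eta_0>0$ such that the following holds. Every smooth $m\in\A_d$ satisfies $J\ge-Cd$. If $J\le C_1d$, then
  \begin{align}\label{eq:apriori}
    Z+\int s^2|f|^2+\int_{\{|w|<\eta_0\}}p\,\xi^2\le Cd,\qquad\int p\le CLd,
  \end{align}
  where $C$ also depends on $C_1$.
\end{lemma}

To locate the skyrmions, we fix $k\in C_c^\infty((1,2))$ with $0\le\pi r^2k\le1$ and $M_k(\infty)=1$. This is possible because $2\log2>1$. For $\eta>0$ let
\begin{align}
  k_\eta(r)=\eta^{-2}k(r/\eta),\qquad\chi_\eta=M_{k_\eta},\qquad\wt\chi_\eta=\wt M_{k_\eta},\qquad\sigma_\eta=k_\eta(|w|)\,\overline{\partial w}.
\end{align}
Both $\chi_\eta$ and $\wt\chi_\eta$ vanish for $r\le\eta$, equal one for $r\ge2\eta$, and have modulus at most one. By \eqref{eq:flux},
\begin{align}\label{eq:gauss}
  \db\big(\chi_\eta(|w|)v\big)=\wt\chi_\eta(|w|)\,\db v+\pi\sigma_\eta ,
\end{align}
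so $\sigma_\eta$ is the charge density seen at scale $\eta$. For $n\ge4$ we measure the defect at this scale by
\begin{align}
  T_n(\eta)=\frac1{\eta^2d}\int\xi_{n,\eta}^2,\qquad\xi_{n,\eta}=\xi\,\one_{\{\eta/(4n)<|w|<4n\eta\}} .
\end{align}
It will be essential that the errors in \eqref{eq:count} below are linear in $T_n(\eta)$.

\begin{lemma}\label{lem:centers}
  For every $n\ge4$ there are $\delta_n,C_n>0$ with the following property. Let $m\in\A_d$ be smooth, $0<\eta\le1/n$, $0<\delta<\delta_n$ and $T=T_n(\eta)$. Then there are points $a_1,\dots,a_N\in D$ with mutual distances greater than $3n\eta$ such that
  \begin{gather}
    \int_{\{\eta/(2n)<|z-a_j|<2n\eta\}}\Big(\min\Big\{\frac{|w-(z-a_j)|}\eta,1\Big\}^2+\xi_{n,\eta}^2\Big)\le C_n\delta\eta^2\quad\text{for all }j,\label{eq:local}\\
    |N-d|+\int_{\R^2\setminus\bigcup_jB_{3\eta}(a_j)}|\sigma_\eta|\le C_n\frac T\delta\,d,\label{eq:count}\\
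    \Big\|\sigma_\eta-\sum_jk_\eta(|\cdot-a_j|)\Big\|_1\le C_n\Big(\sqrt\delta+\frac T\delta\Big)d .\label{eq:L1}
  \end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
  We use \eqref{eq:master} with $q=p\one_{[0,\eta_0)}$, where $\eta_0\le\frac14$ is fixed below. Let $I_1=\int q\,\xi^2$ and $I_2=\int(p-q)$. The last term of \eqref{eq:master} is nonnegative by \eqref{eq:Mp}. For $r\ge\eta_0$ the coefficient of $\Re\db v$ has modulus at most $Cs|\log\eta_0|$. For $r<\eta_0$ its modulus is at most $Cse$. By \eqref{eq:area} and Lemma \ref{lem:p}, for large $d$,
  \begin{align*}
    \int_{\{|w|<\eta_0\}}e^2\le Cd+C\eta_0^2\log^2\eta_0\;I_1 .
  \end{align*}
  Moreover, $\Lambda\ge c$ and $|f|^2\ge\frac12|\db v|^2-\pi^2$. The Cauchy-Schwarz inequality now gives
  \begin{align*}
    J\ge cZ-Cd+\tfrac12I_1+I_2-4\eta_0^2Z-C|\log\eta_0|\,Z^{1/2}\big(d+\eta_0^2I_1\big)^{1/2},
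  \end{align*}
  with constants independent of $\eta_0$. For $\eta_0$ small, Young's inequality yields $J\ge c(Z+I_1+I_2)-Cd$. This proves the lower bound on $J$ and the first estimate in \eqref{eq:apriori}. The second follows from \eqref{eq:area}, since $\int p\le I_2+2dM_p(\eta_0)+I_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:centers}]
  We rescale $z$ and $w$ by the same factor so that $\eta=1$, and write $\xi_n$ and $\sigma$ for $\xi_{n,1}$ and $\sigma_1$. As in the Lipschitz truncation method \cite{AF}, let $Y$ be the set on which the Hardy-Littlewood maximal function of $\xi_n^2$ exceeds $\delta$. Then $|Y|\le CTd/\delta$. We call $x$ \emph{regular} if $x\notin Y$ and $1\le|w(x)|\le2$. Since $k$ is supported in $(1,2)$,
  \begin{align}\label{eq:irregular}
    \int_{\{x\text{ not regular}\}}k(|w|)\big(1+|\nabla w|^2\big)\le C|Y|+CTd\le CTd/\delta .
  \end{align}

  \textit{Step 1: Each regular point determines a center.}
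  Let $x$ be regular. Put
  \begin{align*}
    a=a(x)=x-w(x),\qquad A(a)=\Big\{\frac1{2n}<|z-a|<2n\Big\},\qquad u_a=\min\Big\{|w-(z-a)|,\frac1{4n}\Big\}.
  \end{align*}
  The function $u_a$ is Lipschitz and vanishes at $x$. At points of $A(a)$ where $u_a<\frac1{4n}$ we have $\frac1{4n}<|w|<4n$. Hence $|\nabla u_a|\le\xi_n$ almost everywhere in $A(a)$. Summing Poincar\'e's inequality over the disks $B_{2^{-i}}(x)\subset A(a)$, $i\ge1$, shows that the mean of $u_a$ over $B_{1/2}(x)$ is at most $C\sqrt\delta$. Since $x\notin Y$, Poincar\'e's inequality on the annulus then gives
  \begin{align}\label{eq:ua}
    \int_{B_{2n}(a)}\xi_n^2+\int_{A(a)}\big(u_a^2+|\nabla u_a|^2\big)\le C_n\delta .
  \end{align}
  This implies \eqref{eq:local} for $a$. It also implies that $a$ lies in the domain. Otherwise, by the exterior ball condition, $w=\infty$ on at least a third of $A(a)$.

  \textit{Step 2: Selection of the centers.}
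  If two centers satisfy $|a-a'|\le3n$, then $|A(a)\cap A(a')|\ge1$. Since $\min\{|a-a'|,\frac1{4n}\}\le u_a+u_{a'}$, estimate \eqref{eq:ua} forces $|a-a'|\le C_n\sqrt\delta\le\frac12$. Let $a_1,\dots,a_N$ be a maximal family of centers with mutual distances greater than $3n$. Then every regular $x$ has $|a(x)-a_j|\le\frac12$ for some $j$, and thus
  \begin{align}\label{eq:cover}
    \tfrac12\le|x-a_j|\le\tfrac52 .
  \end{align}
  With \eqref{eq:irregular}, this gives the bound on $\sigma$ in \eqref{eq:count}. Writing $k_j=k(|\cdot-a_j|)$, we also get from \eqref{eq:ua} that
  \begin{align}\label{eq:near}
    \int_{A(a_j)}\Big(|\sigma-k_j|+\big|k(|w|)\det\nabla w-k_j\big|\Big)\le C_n\int_{A(a_j)}\big(u_{a_j}+\xi_n+\xi_n^2\big)\le C_n\sqrt\delta .
  \end{align}

  \textit{Step 3: Counting.}
  By \eqref{eq:ua}, Fubini's theorem and the Sobolev embedding on circles, there is $r_j\in(3,4)$ such that $u_{a_j}<\frac1{4n}$ on $\partial B_{r_j}(a_j)$. On this circle $|w|>\frac52$. Hence
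  \begin{align*}
    d_j=\int_{B_{r_j}(a_j)}k(|w|)\det\nabla w
  \end{align*}
  is the Brouwer degree of the sphere-valued map $w|_{B_{r_j}(a_j)}$ over the disk $B_{5/2}(0)$. In particular, it is an integer. Since $k\le1/\pi$ and $|\det\nabla w|\le2+\xi^2$, the disk $B_{1/(2n)}(a_j)$ contributes at most $\frac1{2n^2}+C_n\delta$ in modulus. By \eqref{eq:near}, the rest contributes $1+O(C_n\sqrt\delta)$. So $d_j=1$ if $\delta_n$ is small.

  The disks $B_{r_j}(a_j)$ are disjoint and contain all regular points. Thus \eqref{eq:deg} and \eqref{eq:irregular} give $|N-d|\le CTd/\delta$. Finally, \eqref{eq:L1} follows by summing \eqref{eq:near} over $j$ and using \eqref{eq:irregular} and \eqref{eq:cover}.
\end{proof}

\subsection{Reduction to Gaussian energies}

We now separate the self-energy of the skyrmions from their interaction, with an error $o(1)$ per skyrmion.

\begin{proposition}\label{prop:lower}
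  Let $m_d\in\A_d$ be smooth, with $J\le Cd$. Then there are scales $\eta=\eta_d\in(e^{-L^{1/2}},e^{-L^{1/4}})$ and distinct points $a_1,\dots,a_N\in D$, with $N=d+o(d)$, such that $\varrho=\Re\sigma_\eta$ satisfies
  \begin{align}\label{eq:flat}
    \|\varrho\|_1\le Cd,\qquad\Big\|\varrho-\sum_j\delta_{a_j}\Big\|_*=o(d).
  \end{align}
  Moreover, put
  \begin{align}\label{eq:F}
    F_d(t)=\frac1d\big\|G_{t/2}*(\varrho-\one_D)\big\|_2^2,\qquad\hat\mu^2=\max\{\mu^2,4\eta^{1/2}\}.
  \end{align}
  Then for all fixed $t_0\in(0,1)$ and $n\ge4$,
  \begin{align}\label{eq:lower}
    \frac Jd\ge c_nT_n(\eps)+2\pi c_*+\pi\log t_0+4\pi^2\int_{t_0}^\infty e^{-\hat\mu^2t}F_d(t)\intd t-Ct_0-o(1),
  \end{align}
  where $c_n>0$ and $C$ do not depend on $t_0$.
\end{proposition}

\begin{proof}
  \textit{Step 1: Choice of the scale.}
  Let $I=(e^{-L^{1/2}},e^{-L^{1/4}})$. By Fubini's theorem and \eqref{eq:apriori},
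  \begin{align*}
    \int_IT_4(\eta)\frac{\mathrm d\eta}\eta\le\frac Cd\int_{\{\eps<|w|<\eta_0\}}\frac{\xi^2}{|w|^2}\le C,\qquad\text{whereas}\qquad\int_I\frac{\mathrm d\eta}{\eta|\log\eta|}=\frac14\log L .
  \end{align*}
  So there is $\eta\in I$ for which $T=T_4(\eta)$ obeys $T|\log\eta|\le C/\log L$. We apply Lemma \ref{lem:centers} with $n=4$ and $\delta=(\log L)^{-1/2}$, and note that
  \begin{align}\label{eq:small}
    \sqrt\delta+\frac T\delta|\log\eta|\to0 .
  \end{align}
  This gives \eqref{eq:flat}, $N=d+o(d)$, and $S:=\int\varrho=d+o(d)$. Below we use repeatedly that $\eta$ and $\eps/\eta^2$ tend to zero faster than any power of $1/L$.

  \textit{Step 2: Calibration of the cores.}
  Write $\chi=\chi_\eta$, $\wt\chi=\wt\chi_\eta$ and $\hat\Lambda=4/\hat\mu^2=\min\{\Lambda,\eta^{-1/2}\}$. We use \eqref{eq:master} with
  \begin{align*}
    q=(1-\chi^2)(p-\pi^2\hat\Lambda).
  \end{align*}
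  By Lemma \ref{lem:p} we have $0\le q\le p$ and $\int q|w|^4|\db v|^2\le C\eta^2Z=o(d)$. For $\eps/(4n)<r<4n\eps$ and large $d$ we have $q\ge2c_n\eps^{-2}$. Thus $\frac12\int q\,\xi^2\ge c_nT_n(\eps)d$. By \eqref{eq:Mp},
  \begin{align}\label{eq:beta}
    \beta:=2\pi L-M_q(\infty)=2\pi|\log\eta|+\pi(1-\theta)-2\pi\alpha+o(1),\qquad\alpha:=\int_1^2\big(1-M_k^2\big)\frac{\mathrm dr}r .
  \end{align}
  Consider the function $4Ls^2-\frac2\pi\wt M_q-\frac2\pi\beta\wt\chi$. For $r\ge2\eta$ it equals $-4L(1-s^2)=O(L\eps^2/\eta^2)$. For $r\le2\eta$ its modulus is at most $Cse$. Indeed, $\wt M_q=\wt M_p$ on $[0,\eta]$, and $\wt M_q=M_q(\infty)+O(1)$ on $[\eta,2\eta]$. By \eqref{eq:e} and \eqref{eq:apriori}, $\int_{\{|w|\le2\eta\}}e^2\le C\eta^2L^3d=o(d)$. Using the Cauchy-Schwarz inequality and the integral of \eqref{eq:gauss}, we find
  \begin{align*}
    \int\Big(4Ls^2-\frac2\pi\wt M_q\Big)\Re\db v=\frac{2\beta}\pi\int\wt\chi\Re\db v+o(d)=-2\beta S+o(d).
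  \end{align*}
  Altogether,
  \begin{align}\label{eq:step2}
    J\ge K+c_nT_n(\eps)d-\beta(2S-d)+\pi(1-\theta)d-o(d),
  \end{align}
  where $K=\int\big(\hat\Lambda s^2|f|^2+\pi^2\hat\Lambda(1-\chi^2)+\chi^2p\big)$.

  \textit{Step 3: The field outside the cores.}
  Let $v_*=\chi(|w|)v$ and $f_*=\one_D\big(\wt\chi(|w|)f+\pi(1-\wt\chi(|w|))\big)$. By \eqref{eq:gauss},
  \begin{align}\label{eq:poisson}
    \db v_*-f_*=\pi(\sigma_\eta-\one_D)\quad\text{in }\R^2 .
  \end{align}
  On $\{|w|\le\eta\}$ we have $v_*=0$ and $f_*=\pi$. On $\{|w|>\eta\}$ we have $s^{-2}\le1+C\eps^2/\eta^2$ and $|v_*|^2\le s^{-2}\chi^2p$. On $D\cap\{|w|\ge2\eta\}$ we have $f_*=f$. Finally, $|f_*|\le|f|+2\pi$ on $\{\eta<|w|<2\eta\}$, and this set has measure at most $C\eta^2\int p\le C\eta^2Ld$. With \eqref{eq:apriori} and $\hat\Lambda\le\eta^{-1/2}$, these facts give
  \begin{align*}
    \|v_*\|_2^2+\hat\Lambda\|f_*\|_2^2\le K+o(d).
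  \end{align*}
  The symbol of $\db$ at frequency $y$ has modulus $|y|/2$. Hence \eqref{eq:poisson} implies, for the Fourier transforms,
  \begin{align*}
    4\pi^2|\mathcal F(\sigma_\eta-\one_D)|^2\le(|y|^2+\hat\mu^2)\big(|\mathcal Fv_*|^2+\hat\Lambda|\mathcal Ff_*|^2\big).
  \end{align*}
  We write $(|y|^2+\hat\mu^2)^{-1}=\int_0^\infty e^{-t(|y|^2+\hat\mu^2)}\intd t$, apply Plancherel's theorem, and drop the imaginary part of $\sigma_\eta$. This yields
  \begin{align}\label{eq:step3}
    K\ge4\pi^2d\int_0^\infty e^{-\hat\mu^2t}F_d(t)\intd t-o(d).
  \end{align}

  \textit{Step 4: Short times.}
  Let $k_j=k_\eta(|\cdot-a_j|)$, $B_j=B_{3\eta}(a_j)$ and $\psi_j=G_t*k_j$. The number
  \begin{align*}
    P(t)=\|G_{t/2}*k_j\|_2^2=\int_{B_j}k_j\psi_j\le\frac C{t+\eta^2}
  \end{align*}
  does not depend on $j$. We test with $\varphi=\max_jG_{t/2}*k_j$, which satisfies $\|\varphi\|_2^2\le NP(t)$ however the points are placed. The function $\psi=G_{t/2}*\varphi$ obeys $0\le\psi_j\le\psi\le C/(t+\eta^2)$. The negative part of $\varrho$ is at most $k_\eta(|w|)|\partial w-1|^2$, so its integral is at most $CTd$. Therefore
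  \begin{align*}
    \|G_{t/2}*\varrho\|_2^2\ge2\int\varrho\,\psi-\|\varphi\|_2^2\ge2\sum_j\int_{B_j}\varrho\,\psi_j-NP(t)-\frac{CTd}{t+\eta^2}.
  \end{align*}
  Next,
  \begin{align*}
    \int_{B_j}\varrho\,\psi_j=P(t)\int_{B_j}\varrho+\int_{B_j}(\varrho-k_j)\big(\psi_j-P(t)\big).
  \end{align*}
  As $P(t)$ is an average of $\psi_j$ over $B_j$, we have $|\psi_j-P(t)|\le C\eta(t+\eta^2)^{-3/2}$ on $B_j$. Moreover, $dF_d(t)\ge\|G_{t/2}*\varrho\|_2^2-2\|\varrho\|_1$. With \eqref{eq:count} and \eqref{eq:L1} we conclude that
  \begin{align*}
    dF_d(t)\ge(2S-d)P(t)-Cd\left(1+\frac{T/\delta}{t+\eta^2}+\frac{(\sqrt\delta+T/\delta)\,\eta}{(t+\eta^2)^{3/2}}\right).
  \end{align*}
  Since $1-Ct\le e^{-\hat\mu^2t}\le1$, integration and \eqref{eq:small} give
  \begin{align}\label{eq:step4}
    d\int_0^{t_0}e^{-\hat\mu^2t}F_d\intd t\ge(2S-d)\int_0^{t_0}P\intd t-Ct_0d-o(d).
  \end{align}

  \textit{Step 5: Matching.}
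  By Newton's theorem,
  \begin{align*}
    \iint k(|x|)k(|y|)\log|x-y|\intd x\intd y=\int_1^2\log r\,(M_k^2)'(r)\intd r=\alpha .
  \end{align*}
  Hence \eqref{eq:E1} and \eqref{eq:beta} give
  \begin{align*}
    4\pi^2\int_0^{t_0}P\intd t&=2\pi\big(|\log\eta|-\alpha+c_*\big)+\pi\log t_0+o(1)\\
    &=\beta-\pi(1-\theta)+2\pi c_*+\pi\log t_0+o(1).
  \end{align*}
  When we combine \eqref{eq:step2}, \eqref{eq:step3} and \eqref{eq:step4}, the divergent terms $\beta(2S-d)$ cancel exactly. In the remaining terms we use $S=d+o(d)$ and obtain \eqref{eq:lower}.
\end{proof}

\section{Analyzing the limit problem}\label{sec:limit}

The next statement no longer involves the magnetization. It will be applied to the centers found at scale $\eta$ and to those found at scale $\eps$.

\begin{proposition}\label{prop:points}
  For each $d$, let $X\subset D$ be a set of $d+o(d)$ points, and let $\varrho\in L^1(\R^2;\R)$ satisfy $\|\varrho-\sum_{a\in X}\delta_a\|_*=o(d)$. Define $F_d$ by \eqref{eq:F}, and suppose that $F_d(t)\to F(t)<\infty$ for every $t>0$. Then $F\ge\Theta-1$. If $F=\Theta-1$ on $(0,\infty)$, then for all $R$ and $\tau$ the set $X$ is $(R,\tau)$-triangular at all but $o(d)$ of its points.
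\end{proposition}

\begin{proof}
  Write $\nu=\sum_{a\in X}\delta_a$, and let $\langle\cdot,\cdot\rangle$ denote the pairing of measures and functions. By assumption, $\|G_{t/2}*\varrho\|_2^2\le C_td$.

  \textit{Step 1: Removal of dense clusters.}
  Choose $M\to\infty$ with $M\|\varrho-\nu\|_*=o(d)$. Tile the plane by half-open squares $\square$ of side $\frac12$. Let $U$ be the union of those that contain more than $M$ points, so that $|U|=o(d)$. The function $G_1*\one_U$ is bounded in $W^{1,\infty}$ and is at least $c$ on $U$. Hence
  \begin{align*}
    c\,\nu(U)\le\langle\varrho,G_1*\one_U\rangle+o(d)\le\|G_1*\varrho\|_2|U|^{1/2}+o(d)=o(d).
  \end{align*}
  Let $X'=X\setminus U$, with counting measure $\nu'\le\nu$. Since $\|G_t*\nu'\|_{W^{1,\infty}}\le C_tM$,
  \begin{align*}
    \|G_{t/2}*\varrho\|_2^2\ge2\langle\varrho,G_t*\nu'\rangle-\langle\nu',G_t*\nu'\rangle\ge\langle\nu',G_t*\nu'\rangle-o(d).
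  \end{align*}
  We also have $\langle\varrho,G_t*\one_D\rangle\le d+o(d)$ and $\|G_{t/2}*\one_D\|_2^2=d-o(d)$. Expanding the square in $F_d$ gives
  \begin{align}\label{eq:pairs}
    \limsup_{d\to\infty}\frac1d\sum_{a,a'\in X'}G_t(a-a')\le F(t)+1 .
  \end{align}
  In particular, the numbers $N_\square=\#(X'\cap\square)$ satisfy $\sum_\square N_\square^2\le Cd$.

  \textit{Step 2: Periodization.}
  Fix $b\in\mathbb N$. The grid of side $b^2$ has $K=(d+o(d))/b^4$ squares that meet $D$. Translate them, together with their points of $X'$, into a horizontal row with gaps of width $b$. Extend the result with horizontal period $K(b^2+b)$ and vertical period $b^2+b$. We obtain a periodic set of density $\lambda\to(1+1/b)^{-2}$. By Theorem \ref{thm:U} and scaling, its $G_t$-energy per point is at least $\lambda\Theta(\lambda t)$.

  In one period, pairs that lie in the same large square contribute at most $\sum_{a,a'\in X'}G_t(a-a')$. All other pairs are at distance at least $b$. By $2N_\square N_{\square'}\le N_\square^2+N_{\square'}^2$ and Gaussian decay, they contribute at most $C_tb^{-1}\sum_\square N_\square^2\le C_td/b$. Letting $d\to\infty$ and then $b\to\infty$, we get
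  \begin{align}\label{eq:pairs2}
    \liminf_{d\to\infty}\frac1d\sum_{a,a'\in X'}G_t(a-a')\ge\Theta(t).
  \end{align}
  With \eqref{eq:pairs}, this proves $F\ge\Theta-1$.

  \textit{Step 3: The case of equality.}
  If $F=\Theta-1$, the averages in \eqref{eq:pairs2} converge to $\Theta(t)$ for every $t>0$. The continuity theorem for Laplace transforms \cite[Section XIII.1]{Fel} then gives the vague convergence
  \begin{align*}
    \frac1d\sum_{a\ne a'\in X'}\delta_{|a-a'|^2}\to\sum_{a\in\triangle\setminus\{0\}}\delta_{|a|^2}\quad\text{on }[0,\infty).
  \end{align*}
  Let $r_\triangle=(4/3)^{1/4}$ be the minimal distance in $\triangle$, and fix a small $\vartheta>0$. Call two distinct points \emph{close} if their distance is less than $r_\triangle-\vartheta$, and \emph{neighbors} if it is at most $r_\triangle+\vartheta$. Then $X'$ contains $o(d)$ close pairs and $6d+o(d)$ ordered pairs of neighbors.

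  Remove from $X'$ the $o(d)$ points that belong to close pairs, and call the remaining set $X''$. Let $\bar N_\square$ be the number of points removed from $\square$. Any two points of one square are close, so
  \begin{align*}
    \sum_\square\bar N_\square^2\le\sum_\square\bar N_\square+\sum_\square N_\square(N_\square-1)=o(d).
  \end{align*}
  By the Cauchy-Schwarz inequality and $\sum_\square N_\square^2\le Cd$, only $o(d)$ pairs of neighbors are lost. For small $\vartheta$, each point of $X''$ has at most six neighbors in $X''$. Hence all but $o(d)$ of them have exactly six.

  Call a point of $X$ exceptional if it is not in $X''$ or has fewer than six neighbors there. There are $o(d)$ exceptional points. Since $X''$ is separated, for every fixed $R'$ all but $o(d)$ points $x\in X$ have no exceptional point in $B_{R'}(x)$.

  It remains to see that $X$ is $(R,\tau)$-triangular at each such $x$, provided $\vartheta$ and $1/R'$ are small in terms of $R$ and $\tau$. Otherwise we take counterexamples with $\vartheta\to0$ and $R'\to\infty$, translate $x$ to the origin, and pass to a local Hausdorff limit. The limit set is $r_\triangle$-separated, and each of its points has six others at distance $r_\triangle$. These six must form a regular hexagon, so the limit contains a rotated copy of $\triangle$. By separation it contains nothing else. This contradicts the choice of the counterexamples.
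\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let $m_d$ be any sequence with $\E(m_d)\le E_d+o(\mu^2\eps^2d)$. This hypothesis and \eqref{eq:split} are stable under sufficiently small perturbations in $H^1$, so we may assume that $m_d$ is smooth. By Lemma \ref{lem:rewrite} and Proposition \ref{prop:upper},
  \begin{align}\label{eq:Jup}
    J\le2\pi W(\mu)d+o(d).
  \end{align}
  Let $\eta$, $\varrho$ and $F_d$ be given by Proposition \ref{prop:lower}.

  \textit{Step 1: The energy.}
  The functions $F_d$ are nonnegative, nonincreasing and convex. By \eqref{eq:lower} they are bounded at each $t>0$. Every subsequence therefore has a further subsequence along which $\mu\to\mu_0$, hence $\hat\mu\to\mu_0$, and $F_d\to F$ locally uniformly. Proposition \ref{prop:points} gives $F\ge\Theta-1$. By \eqref{eq:W},
  \begin{align*}
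    2\pi W(\mu_0)=2\pi c_*+\pi\log t_0+4\pi^2\int_{t_0}^\infty e^{-\mu_0^2t}(\Theta-1)\intd t+O(t_0).
  \end{align*}
  We apply Fatou's lemma in \eqref{eq:lower} and then let $t_0\to0$. The result is
  \begin{align*}
    \liminf_{d\to\infty}\Big(\frac Jd-2\pi W(\mu)-c_nT_n(\eps)\Big)\ge4\pi^2\int_0^\infty e^{-\mu_0^2t}(F-\Theta+1)\intd t\ge0 .
  \end{align*}
  We compare this with \eqref{eq:Jup}. As the subsequence was arbitrary, we obtain along the whole sequence
  \begin{align}\label{eq:limits}
    J=2\pi W(\mu)d+o(d),\qquad F_d\to\Theta-1,\qquad T_n(\eps)\to0\quad\text{for every }n\ge4 .
  \end{align}
  The first relation and \eqref{eq:EJ} prove \eqref{eq:main}.

  \textit{Step 2: Splitting.}
  Let $C_n\ge4n$ be larger than the constants in Lemma \ref{lem:centers} and in this step. By \eqref{eq:limits} and a diagonal argument, there are $n=n_d\to\infty$ and $\delta=\delta(d)<\delta_n$ such that
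  \begin{align*}
    n\eps\to0,\qquad C_n\big(\delta^{1/4}+T_n(\eps)/\delta\big)\to0 .
  \end{align*}
  We apply Lemma \ref{lem:centers} at scale $\eps$. It yields a set $X\subset D$ of $d+o(d)$ points, for which the disks $B_{n\eps}(a)$ are disjoint. We put $X_d=\ell X$.

  For $a\in X$ let $\Phi_a=\Phi((\cdot-a)/\eps)$, and define
  \begin{align*}
    U_a=\Big\{\frac\eps{2n}<|z-a|<n\eps,\ |w-(z-a)|\le\delta^{1/4}\eps\Big\}.
  \end{align*}
  By \eqref{eq:local}, $U_a$ fills this annulus up to a set of measure $C_n\delta^{1/2}\eps^2$. On $U_a$ the chain rule gives $\eps|\nabla(m_d-\Phi_a)|\le C(\delta^{1/4}+\xi_{n,\eps})$. Hence, uniformly in $a$,
  \begin{align*}
    \int_{U_a}|\nabla(m_d-\Phi_a)|^2+\int_{\R^2\setminus U_a}|\nabla\Phi_a|^2\le C_n\delta^{1/2}+Cn^{-2}=o(1).
  \end{align*}
  In particular, $\int_{U_a}|\nabla m_d|^2=8\pi+o(1)$. By \eqref{eq:excess} and \eqref{eq:apriori}, the total Dirichlet energy is $8\pi d+o(d)$. So only $o(d)$ of it lies outside $\bigcup_aU_a$, and (i) follows.

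  \textit{Step 3: Crystallization.}
  Subtracting the identities \eqref{eq:gauss} at the scales $\eps$ and $\eta$ gives
  \begin{align*}
    \pi(\sigma_\eps-\sigma_\eta)=\db\big((\chi_\eps-\chi_\eta)(|w|)\,v\big)-(\wt\chi_\eps-\wt\chi_\eta)(|w|)\,\db v .
  \end{align*}
  Both differences of cutoffs vanish outside $\{\eps<|w|<2\eta\}$. On this set $s\ge\frac12$, $|v|\le C\eta p$ and $1\le C\eta^2p$. Thus \eqref{eq:apriori} gives $\|\sigma_\eps-\sigma_\eta\|_*\le C\eta Ld=o(d)$. Together with \eqref{eq:L1} at scale $\eps$, this shows
  \begin{align}\label{eq:flat2}
    \Big\|\varrho-\sum_{a\in X}\delta_a\Big\|_*=o(d).
  \end{align}
  Now (iii) follows from \eqref{eq:limits} and Proposition \ref{prop:points}.

  \textit{Step 4: Uniform filling.}
  Let $\varphi\in C_c^\infty(\R^2)$ and $\varphi_\ell=\varphi(\ell\,\cdot)$. For fixed $t$ we have $\|G_{t/2}*\varphi_\ell-\varphi_\ell\|_\infty\to0$, and $\|\varphi_\ell\|_2^2\le C_\varphi d$. With \eqref{eq:flat2} and $\|\varrho\|_1\le Cd$ we get
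  \begin{align*}
    \frac1d\Big|\sum_{a\in X}\varphi_\ell(a)-\int_D\varphi_\ell\Big|\le C_\varphi F_d(t)^{1/2}+o(1).
  \end{align*}
  Since $\Theta(t)\to1$ as $t\to\infty$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
  For fixed parameters, \eqref{eq:eps} gives
  \begin{align*}
    \eps=\frac{\kappa\ell}{4\pi},\qquad\mu^2=\ell^2\Big(\frac{\kappa^2}2+Q-1+h\Big),\qquad(1-\theta)\mu^2=\ell^2\Big(\frac{\kappa^2}4+Q-1\Big),
  \end{align*}
  each up to a relative error $O(d^{-1}\log d)$. In particular, $\mu^2\eps^2d$ is of order $1/d$. Squaring the first relation in \eqref{eq:eps} gives $\kappa^2\ell^2=16\pi^2\eps^2+16\pi\mu^2\eps^2L+o(\mu^2\eps^2)$. So \eqref{eq:main} becomes
  \begin{align*}
    E_d=8\pi d-\kappa^2|\Omega|+8\pi\mu^2\eps^2d\,\Big(L+W(0)-\frac{1-\theta}2+o(1)\Big).
  \end{align*}
  As in section \ref{sec:upper}, $W(0)$ is the regular part at the pole of the Green function of $\R^2/\triangle$. Kronecker's limit formula gives $W(0)=-\log\big(2\pi(3/4)^{1/4}|\eta_{\mathrm D}(e^{i\pi/3})|^2\big)$, where $\eta_{\mathrm D}$ is Dedekind's function. The classical value $|\eta_{\mathrm D}(e^{i\pi/3})|=3^{1/8}\Gamma(1/3)^{3/2}/(2\pi)$ yields $16\pi^2e^{2W(0)}=c_\triangle$. This proves \eqref{eq:intro}.
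\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chem}]
  We have
  \begin{align*}
    \int_\Omega|\nabla m|^2-\lambda\mathcal N(m)=\Big(1-\frac\lambda{8\pi}\Big)\int_\Omega|\nabla m|^2+\frac\lambda{8\pi}\int_\Omega|\partial_1m+m\times\partial_2m|^2 ,
  \end{align*}
  which is coercive and weakly lower semicontinuous. The DMI term is weakly continuous and bounded by $C\|\nabla m\|_2$. So a minimizer exists. It minimizes $\E$ in its own degree, and this degree minimizes $e_d+\tau d$ over $d\in\mathbb Z$. Here $\tau=8\pi-\lambda$ and $e_d=E_d-8\pi d+\kappa^2|\Omega|$.

  The derivation of \eqref{eq:bog} is valid for any positive $\eps$ and $\ell$. Taking both equal to one and completing the square gives
  \begin{align*}
    \E(m)-8\pi\mathcal N(m)+\kappa^2|\Omega|\ge\kappa^2\int_\Omega(1-s^2).
  \end{align*}
  Hence $e_d\ge0$. If $e_d=0$, a minimizing sequence would converge to $-e_3$ in $L^2$ and be bounded in $H^1$. Its DMI energy would then vanish in the limit, forcing $e_d\ge\kappa^2|\Omega|$. So $e_d>0$ for all $d$. Since $\E\ge-C$, we also have $e_d\ge8\pi|d|-C$ for $d\le0$.

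  By \eqref{eq:intro}, $e_d=(A+o(1))d^{-1}\log d$ as $d\to+\infty$, with $A=\kappa^2|\Omega|^2(\kappa^2+2(Q-1+h))/(8\pi)$. Put $d_*=(A|\log\tau|/(2\tau))^{1/2}$. Testing with $\lceil d_*\rceil$ shows that the minimum of $e_d+\tau d$ is at most $(2+o(1))\tau d_*$, which tends to zero. The minimizing degree $d$ therefore tends to $+\infty$ and satisfies $c/(\tau d_*)\le d\le3d_*$. Thus $\log d=(\frac12+o(1))|\log\tau|$, and
  \begin{align*}
    (1+o(1))\frac{d_*}d+\frac d{d_*}\le2+o(1).
  \end{align*}
  Hence $d/d_*\to1$, and Corollary \ref{cor:fixed} gives the remaining assertions.
\end{proof}

\begin{remark}\label{rem:without}
  For fixed parameters, the following does not depend on Theorem \ref{thm:U}. Proposition \ref{prop:upper} and Lemma \ref{lem:apriori} give $\inf J=O(d)$, which is \eqref{eq:intro} with error $O(1/d)$. Since $\mu_0=0$, estimate \eqref{eq:lower} shows that every limit $F$ is integrable at infinity, so $F(t)\to0$ as $t\to\infty$. By Step 4 of the proof of Theorem \ref{thm:main}, the $d+o(d)$ points $a_j$ of Proposition \ref{prop:lower} are then uniformly distributed. By Step 3 of the proof of Lemma \ref{lem:centers}, $w$ covers $B_{2\eta}(0)$ with degree one from within each of the disjoint disks $B_{4\eta}(a_j)$. Each of these disks therefore carries Dirichlet energy at least $8\pi-o(1)$, and only $o(d)$ remains outside them.
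\end{remark}

\end{document}
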